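\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\bn}{\bar\nu}
\newcommand{\bp}{\bar\phi}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title[Harmonicity of Patterson--Sullivan measures]{Harmonicity of Patterson--Sullivan measures and Poisson boundaries of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a finitely generated acylindrically hyperbolic group with an arbitrary word metric. We construct a fully supported random walk on $\G$, with a finite stretched exponential moment, whose harmonic measure lies in the Patterson--Sullivan class of that metric. This class is then the Poisson boundary of the walk, and the walk attains equality $h=\ell v$ in Guivarc'h's inequality. The result covers mapping class groups and $\operatorname{Out}(F_n)$ with any finite generating set. We assume no contraction property of the word metric and no continuity of Radon--Nikodym derivatives.
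\end{abstract}
\maketitle

Lebesgue measure on the circle at infinity of the hyperbolic plane can be found in two ways. It is the law of the endpoint of Brownian motion. It is also the measure that transforms conformally: in the disk model an isometry $g$ multiplies it by the Poisson kernel
\[
\frac{1-|g0|^2}{|z-g0|^2}=e^{-b_z(g0)},
\]
where $b_z$ is the Busemann function at $z$. Both constructions make sense for a group $\G$ with a finite symmetric generating set $S$, but there they have no evident reason to agree.

For the first, take a probability measure $\mu$ on $\G$ and the random walk $\omega_n=g_1\cdots g_n$ with independent increments of law $\mu$. A measure $\phi$ on a $\G$-space is \emph{$\mu$-stationary} if $\mu*\phi:=\sum_g\mu(g)\,g\phi$ equals $\phi$. A stationary probability measure is the \emph{Poisson boundary} if $f\mapsto(g\mapsto\int f\,d(g\phi))$ identifies $L^\infty(\phi)$ with the bounded $\mu$-harmonic functions.

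For the second, let $d(x,y)=|x^{-1}y|$ be the word metric and $v=\lim\frac1n\log\#\{|g|=n\}$ its growth rate. Send $g$ to the function $d(\cdot,g)-|g|$ and take the closure under pointwise convergence. The added functions form the \emph{horofunction boundary} $\partial_h\G$. A \emph{Patterson--Sullivan measure} is a weak limit $\nu$, as $s\downarrow v$, of the probability measures $\nu_s$ on $\G$ proportional to $e^{-s|g|}$. It lives on $\partial_h\G$ and satisfies
\begin{equation}\label{conf}
\frac{d(g\nu)}{d\nu}(b)=e^{-v\,b(g)}.
\end{equation}
Fix an order on $S$. Each $b\in\partial_h\G$ determines a geodesic ray $\gamma(b)=(\gamma_n)$ from $e$: at every step use the first generator that lowers $b$ by one.

The two constructions are related by Guivarc'h's inequality \cite{Gui}. If $\mu$ has finite first moment, its entropy $h=\lim H(\mu^{*n})/n$ and its drift $\ell=\lim|\omega_n|/n$ satisfy $h\le\ell v$. Vershik \cite{Ver} raised the problem of equality, which says that the walk explores the group as efficiently as its speed allows. On hyperbolic groups, a finitely supported walk attains equality exactly when its harmonic measure is in the Patterson--Sullivan class \cite{BHM,Tan}. Gou\"ezel, Math\'eus and Maucourant \cite{GMM} showed that this never happens for a symmetric generating measure of finite support unless the group is virtually free.

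In the other direction, Furstenberg \cite{Fur} realized Lebesgue measure as the harmonic measure of an infinitely supported walk on a lattice. Connell and Muchnik \cite{CM,CM2} extended this to continuous quasiconformal measures on boundaries of Gromov hyperbolic spaces, and to Gibbs measures. They obtained a finite first moment for cocompact actions on CAT$(-1)$ spaces, and Li \cite[Appendix]{LNP} obtained an exponential moment for convex cocompact Kleinian groups. In \cite{CM} they express the hope of reaching groups that are only nonpositively curved.

We solve this inverse problem, at the level of measure classes, for every word metric on every acylindrically hyperbolic group. These are the groups with a non-elementary acylindrical action on a hyperbolic space \cite{Osi}. They include the non-elementary hyperbolic and relatively hyperbolic groups, the non-elementary CAT$(0)$ groups of rank one, most mapping class groups, and $\operatorname{Out}(F_n)$. Such a group acts in this way on a quasi-tree $X$ which is one of its infinite-valence Cayley graphs (see Section \ref{background}).

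\begin{theorem}[Stationarity]\label{main1}
Let $\G$ be an acylindrically hyperbolic group with any finite symmetric generating set, and let $\nu$ be a Patterson--Sullivan measure of the word metric. For $\nu$-almost every $b$ the ray $\gamma(b)$ converges to a point $\xi(b)\in\partial X$. Put $\bn=\xi_*\nu$. There is a probability measure $\mu$ with support $\G$ such that
\[
\sum_g\mu(g)\exp(|g|^\tau)<\infty\quad\text{for some }\tau>0,
\]
and whose hitting measure on $\partial X$ is equivalent to $\bn$, with bounded density.
\end{theorem}

\begin{theorem}[Poisson Boundary]\label{main2}
For this measure $\mu$:
\begin{enumerate}
\item $h=\ell v$;
\item the Poisson boundary is $\partial X$ with the measure class of $\bn$;
\item almost surely, $d(\omega_n,\gamma_{\lfloor\ell n\rfloor}(b))=o(n)$ for every $b$ in a fixed set of full $\nu$-measure such that $\xi(b)=\lim\omega_n$.
\end{enumerate}
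\end{theorem}

The quasi-tree is only an auxiliary object. By Lemma \ref{cells}, $(\partial X,\bn)$ is the quotient of $(\partial_h\G,\nu)$ that identifies horofunctions with bounded difference. The same walk also works for all hyperbolic actions at once.

\begin{corollary}\label{cor}
Let $\G$ act non-elementarily on a separable geodesic hyperbolic space $Y$, and let $o\in Y$. For $\nu$-almost every $b$ the sequence $\gamma_n(b)o$ converges in $\partial Y$. The law of the limit is equivalent to the hitting measure of $\mu$ on $\partial Y$. If the action is acylindrical, this measure class is the Poisson boundary.
\end{corollary}

\begin{example}
The mapping class group of a closed orientable surface of genus at least two acts acylindrically on the curve graph, which is hyperbolic \cite{MM,Bow}. So every finite generating set defines a Patterson--Sullivan class on the boundary of the curve graph, and this class is the Poisson boundary of a walk of maximal entropy. The first two assertions of the corollary also apply to $\operatorname{Out}(F_n)$, $n\ge3$, acting on the free factor graph \cite{BF}.
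\end{example}

\begin{remark}
The measure $\mu$ that we construct need not be symmetric, and we do not obtain an exponential moment. We also do not claim that $\bn$ itself is stationary.
\end{remark}

As in \cite{CM}, we write a measure as a positive sum of its own translates by repeatedly subtracting spikes. Two difficulties are new. First, loxodromic elements need not be strongly contracting in the word metric \cite{RV}. A geodesic may then bypass a long hyperbolic segment because of what it does much later, so the derivatives \eqref{conf} need be neither spikes nor continuous on $\partial X$. We repair this by multiplying $\nu$ by a weight defined through a minimax problem. Second, several horofunctions may have the same endpoint, which is already possible for hyperbolic groups. We replace continuity by the fact that, beyond a suitable point of a ray, all the densities involved lie in one finite-dimensional space.

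The geometric tools have close relatives in earlier work. Lemma \ref{cut} is a form of the superlinear divergence of Sisto \cite{Sis} and Mathieu--Sisto \cite{MS}. Choi \cite{Cho} and Ding--Yang \cite{DY1,DY2} use such estimates for counting in arbitrary word metrics, and \cite{DY2} proves growth gaps related to those of Section \ref{counting}. The counting arguments there adapt the extension technique of Yang \cite{Yan} and the Schottky technique of Gou\"ezel \cite{Gou}. The rays $\gamma(b)$ come from Coornaert--Papadopoulos \cite{CP}.

Section \ref{background} sets up the geometry, and Section \ref{counting} shows that most geodesics advance steadily in $X$. Section \ref{ps} treats Patterson--Sullivan measures. The spikes are constructed in Section \ref{spikes}, and Section \ref{basis} shows that they form a positive basis. The two theorems are proved in Section \ref{moment} and the corollary in Section \ref{appl}.

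\section{Background on acylindrically hyperbolic groups}\label{background}

\subsection{A quasi-tree}
An action is \emph{acylindrical} if for each $r$ there is a bound on the number of elements that move each of two sufficiently distant points by at most $r$. By Balasubramanya \cite{Bal}, $\G$ has a generating set whose Cayley graph $X$ is quasi-isometric to a tree, with the action on $X$ acylindrical and non-elementary. We add $S$ to this set, which preserves these properties. Let $\rho\le d$ be the metric of $X$, and put $\|g\|=\rho(e,g)$ and $\overline X=\G\cup\partial X$.

Balls $B(x,r)$, word paths and their lengths refer to $d$. A word path is also a path in $X$. Gromov products $(x\cdot y)_p$ refer to $\rho$, and \emph{near} means at $\rho$-distance $O(1)$. We write $[x,\zeta]$ for a geodesic of $X$ or, if $\zeta\in\partial X$, for a ray that is geodesic up to a uniform additive error. The \emph{center} of three points is a point near all three sides of their triangle. The constants $C,c>0$ and those implicit in $O(\cdot)$ and $\asymp$ depend only on $\G,S,X,\nu$ and on parameters already fixed.

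We use two properties of $X$ besides hyperbolicity. The first follows from acylindricity: if $\|u\|$ is large in terms of $r$, then for all $y,y'$
\begin{equation}\label{acyl}
\#\{x\in\G:\rho(x,y)\le r,\ \rho(xu,y')\le r\}=O_r(1).
\end{equation}
Indeed, if $x$ and $x_0$ are in this set, then $x_0^{-1}x$ moves $e$ and $u$ by at most $2r$. The second is the \emph{bottleneck property} \cite{Man}: every path from $x$ to $\zeta$ passes near every point of $[x,\zeta]$.

For an integer $0\le t\le\rho(p,\zeta)$, let $U_t(p,\zeta)$ be the component of $\{x:\rho(p,x)\ge t\}$ containing $\zeta$. A boundary point belongs to the component that contains the tails of the sequences converging to it. The two properties ``hyperbolic'' and ``bottleneck'' give a constant $\Delta$ with
\begin{equation}\label{comp}
(\zeta\cdot\zeta')_p\ge t+\Delta\ \Longrightarrow\ U_t(p,\zeta)=U_t(p,\zeta')\ \Longrightarrow\ (\zeta\cdot\zeta')_p\ge t-\Delta .
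\end{equation}
In particular, a path along which $\|\cdot\|\to\infty$ converges in $\partial X$. If $z$ is near $[y,\xi]$, then
\begin{equation}\label{concat}
\begin{aligned}
U_t(y,\xi)&=U_t(y,z)&&\text{for }t\le\rho(y,z)-O(1),\\
U_t(y,\xi)&\supset U_{t'}(z,\xi)&&\text{for }t'=(t-\rho(y,z))_++O(1).
\end{aligned}
\end{equation}

\subsection{Windows}
Mark points at spacing $L$ along a geodesic of $X$. A \emph{window} is a pair of consecutive marks. A path \emph{visits} a mark when it comes within $\rho$-distance $r_0$ of it. We fix $r_0$ large in terms of $X$, and then $L\ge100r_0$ large. By the bottleneck property, a path from $x$ to $\zeta$ visits all marks lying along $[x,\zeta]$ (up to the thinness constant of triangles), and its first visits occur in order. Its \emph{crossing time} for a window is the time between the first visits to the two marks. If a path has crossed $J$ consecutive windows by time $aLJ+A$, where $a\ge1$, then
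\begin{equation}\label{markov}
\text{at most $J/4+A$ of them have crossing time greater than $4aL$.}
\end{equation}

\begin{lemma}\label{window}
For each $T$ there is $\Xi(T)$ with the following property. If two word paths of length at most $T$ both visit both marks of a window, then all their points are within word distance $\Xi(T)$ of each other.
\end{lemma}

\begin{proof}
Let the visits be at $x,xu$ and at $x',x'u'$. Translate so that $x=e$. There are finitely many $u,u'\in B(e,T)$, and for each pair \eqref{acyl} leaves finitely many $x'$.
\end{proof}

Let $\kappa\ge1$ be a parameter, to be fixed in Section \ref{counting}. Throughout, $m\ge1$. A word path $(\alpha_i)$ is \emph{$m$-straight} if $j-i\le3\kappa\rho(\alpha_i,\alpha_j)+m$ for all $i\le j$.

\begin{lemma}\label{sync}
If two $m$-straight paths from the same point end at points $z,z'$ that are near each other, then $d(z,z')=O(m)$.
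\end{lemma}

\begin{proof}
Run both paths backward and put marks on the geodesic from $z$ to their common origin. Let $J=Cm$ with $C$ large. If there are fewer than $J$ windows, both paths have length $O(m)$. Otherwise, by \eqref{markov}, each path crosses more than half of the first $J$ windows in time at most $12\kappa L$. So they share such a window. Both reach it in time $O(m)$, and Lemma \ref{window} applies.
\end{proof}

\subsection{Cut points}
We call $\zeta\in\overline X$ \emph{$A$-accessible from $p$} if
\[
d(p,U_t(p,\zeta))\le10\kappa t+A\quad\text{for all integers }0\le t\le\rho(p,\zeta),
\]
and, when $\zeta\in\G$, also $d(p,\zeta)\le10\kappa\rho(p,\zeta)+A$. Any $x\in\G$ is $d(p,x)$-accessible from $p$. If a word path $\alpha$ from $p$ to $\zeta$ satisfies $i\le3\kappa\rho(p,\alpha_i)+m$ for all $i$, then its last point at $\rho$-distance $t$ from $p$ shows that
\begin{equation}\label{access}
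d(p,U_t(p,\zeta))\le3\kappa t+m .
\end{equation}

\begin{lemma}[Cut Lemma]\label{cut}
For each $\epsilon>0$ there is $C_\epsilon$ with the following property. Suppose $x\in\G$ is $A'$-accessible from $p$, $\xi\in\partial X$ is $A$-accessible from $p$, and $(x\cdot\xi)_p\le A$, where $A\ge1$. Let $\gamma$ be a word geodesic ray from $x$ converging to $\xi$, with $\liminf\rho(x,\gamma_i)/i\ge1/(3\kappa)$. Then $d(p,\gamma)\le\epsilon A'+C_\epsilon A$.
\end{lemma}

\begin{proof}
We may take $A,A'$ to be positive integers. Put marks on $[x,\xi]$, one of them at the center of $x,p,\xi$. This center is within $\rho$-distance $A+O(1)$ of $p$.

Join $p$ by successive word geodesics to closest points of the sets $U_{2^jA}(p,\xi)$, $j=0,1,\dots$. The resulting path $\alpha^+$ visits the $J$-th mark on the side of $\xi$ by time $C(JL+A)$. In the same way we get a path $\alpha^-$ from $p$ to $x$. It visits the $J$-th mark on the side of $x$ by time $C(JL+A+A')$, and its length is at most $C(\rho(p,x)+A')$. Call a window \emph{fast} if the path $\alpha^\pm$ on its side crosses it in time at most $4CL$. By \eqref{markov}, the first $J$ windows include at least $3J/4-O(A)$ fast ones on the side of $\xi$, and at least $3J/4-O(A+A')$ on the side of $x$.

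Let $T\ge\max(4CL,20\kappa L)$. For large $J$, the ray $\gamma$ crosses at least $3J/4$ of the first $J$ windows on the side of $\xi$ in time at most $T$. Hence there is a first fast window on that side which $\gamma$ crosses in time at most $T$. Let $y^+$ be the point where $\gamma$ enters it. On the side of $x$, take the window with these two properties closest to the center, and let $y^-$ be the point where $\gamma$ leaves it. If there is none, put $y^-=x$. Let $n^\pm$ count the fast windows between the center and $y^\pm$. Lemma \ref{window} gives
\[
d(p,y^+)\le\Xi(T)+O(n^++A),\qquad d(p,y^-)\le\Xi(T)+O(n^-+A+A'),
\]
with implicit constants independent of $T$. The geodesic $\gamma$ spends more than $T$ in each of these $n^++n^-$ windows, so
\[
T(n^++n^-)\le d(y^-,y^+)\le2\Xi(T)+O(n^++n^-+A+A').
\]
For large $T$ this gives $n^+=O((\Xi(T)+A+A')/T)$. Insert this in the bound for $d(p,y^+)$ and choose $T$ in terms of $\epsilon$.
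\end{proof}

\section{Regularity of typical geodesics}\label{counting}

\subsection{Counting estimates}
For $F\subset\G$ put $Z(F)=\sum_{g\in F}e^{-v|g|}$. Sphere sizes are submultiplicative, so $a_n:=Z\{|g|=n\}$ satisfies $a_n\ge1$ and $a_{n+k}\le a_na_k$. The constants in this subsection do not depend on $\kappa$.

\begin{lemma}\label{kraft}
Uniformly in $t\ge0$ and $\zeta\in\overline X$, we have $Z\{x:\|x\|=t\}=O(1)$ and $Z\{x:(e\cdot\zeta)_x\le r\}=O_r(1)$.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_4$ be large powers of four independent loxodromic elements, which exist by \cite[Theorem 1.1]{Osi}. The eight points $f_i^{\pm1}$ have pairwise Gromov products bounded independently of the power. So any point of $\overline X$ has a large product with at most one of them.

Let $F$ be either of the two sets, with $\zeta=e$ in the first case. Given $x\in F$ and $g\in\G$, we can choose $f\in\{f_1,\dots,f_4\}$ such that $(x^{-1}\cdot f)_e$, $(x^{-1}\zeta\cdot f)_e$ and $(f^{-1}\cdot g)_e$ are all $O(1)$. Put $y=xfg$. If the powers are large enough, then $x$ and $xf$ are near $[e,y]$, and $(y\cdot\zeta)_x=O(1)$. In the first case $\|x\|=t$. In the second case $\|x\|=(y\cdot\zeta)_e+O(r+1)$. So $y$ determines $\|x\|$ up to a bounded error. By \eqref{acyl}, the map $(x,g)\mapsto y$ has bounded fibers. Hence for $v<s<v+1$,
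\[
\sum_{x\in F}e^{-s|x|}\sum_{g\in\G}e^{-s|g|}\le C\sum_{y\in\G}e^{-s|y|}<\infty,
\]
where $C$ depends on $r$ in the second case. Divide and let $s\downarrow v$.
\end{proof}

\begin{lemma}\label{count}
There is $C_1\ge1$ such that:
\begin{enumerate}
\item $a_n\le C_1$ for all $n$;
\item for each $\kappa\ge1$ there are arbitrarily large $M$ with
$Z\{u:|u|=M,\ \|u\|<M/\kappa\}\le C_1/\kappa$;
\item $Z\{u:|u|=n,\ (u\cdot\zeta)_e\ge t\}\le C_1/t$ for all $n$, $t>0$ and $\zeta\in\overline X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\|x\|\le|x|$, Lemma \ref{kraft} gives $\sum_{k\le n}a_k\le C(n+1)$. So some $k\le n$ has both $a_k\le3C$ and $a_{n-k}\le3C$, and then $a_n\le9C^2$.

(2) The sum of these weights over $n\le M\le2n$ is at most $C(2n/\kappa+1)$. Take the smallest term, for any $n\ge\kappa$.

(3) Let $F_j$ be the set of points near the point of $[e,\zeta]$ at distance $j$ from $e$. A word geodesic from $e$ to $u$ meets $F_j$ for each $j\le t$. By (1), the weight in question is therefore at most $C\,Z(F_j)$. By Lemma \ref{kraft}, $\sum_jZ(F_j)=O(1)$. Average over $j\le t$.
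\end{proof}

\subsection{Chains}
We use two more parameters $R$ and $M$, with $R$ large in terms of $X$ and $M\ge20\kappa(R+L)$. Put $K=100\kappa$.

\begin{definition}
A point $y$ \emph{screens} $x$ from $\zeta\in\overline X$ if $x$ and $\zeta$ do not lie in a common component of $\{\rho(y,\cdot)\ge R\}$. A pair $(x,y)$ is a \emph{link} toward $\zeta$ if $d(x,y)=M$, $\rho(x,y)\ge M/\kappa$, and $y$ screens $x$ from $\zeta$.

A \emph{chain} toward $\zeta$ is a finite sequence of points of $\G$. Each step is either a link toward $\zeta$ or is declared a \emph{jump}. Links cost nothing, and a jump $(x,y)$ costs $2d(x,y)+K\rho(x,y)$. The \emph{length} of a chain is the sum of the $d$-lengths of its steps. Let $\Lambda_\zeta(x,y)$ be the least cost of a chain from $x$ to $y$.
\end{definition}

Let $\beta=\rho(\cdot,\zeta)$ if $\zeta\in\G$. If $\zeta\in\partial X$, let $\beta$ be a pointwise limit of functions $\rho(\cdot,\zeta_n)-\|\zeta_n\|$ with $\zeta_n\to\zeta$. The function $\beta$ is $1$-Lipschitz for $\rho$. Along a link it drops by at least $\rho(x,y)-2R\ge\rho(x,y)/2$.

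Consider a chain from $x$ to $y$ whose jumps have total $d$-length $J_d$ and total $\rho$-length $J_\rho$. Its cost is $2J_d+KJ_\rho$, and
\begin{equation}\label{chain}
\begin{aligned}
\text{total $\rho$-length of its links}&\le2(\beta(x)-\beta(y)+J_\rho),\\
\text{its length}&\le2\kappa(\beta(x)-\beta(y)+J_\rho)+J_d .
\end{aligned}
\end{equation}
In particular, a chain of length $n$ and cost at most $n/8+m$, where $m\ge0$, satisfies
\begin{equation}\label{progress}
n\le3\kappa(\beta(x)-\beta(y))+m .
\end{equation}
When we speak of the cost of a given sequence of points, every step that is a link is counted as one.

\begin{proposition}\label{ld}
The parameters $\kappa,R,M$ can be chosen so that the following holds for all $k\ge1$ and $\zeta\in\overline X$. Among the sequences $x_0,\dots,x_k=e$ with $d(x_{l-1},x_l)=M$, at most $2^{-k}e^{vkM}$ have cost toward $\zeta$ greater than $kM/100$.
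\end{proposition}

\begin{proof}
Take $M$ as in Lemma \ref{count}(2) and put $u_l=x_{l-1}^{-1}x_l$. Call the $l$-th step \emph{slow} if $\|u_l\|<M/\kappa$. Call it \emph{blocked} if $x_l$ does not screen $x_{l-1}$ from $\zeta$. A slow step costs at most $102M$, a blocked step costs at most $(2+K)M$, and all other steps are links. So a sequence of cost greater than $kM/100$ has more than $k/20400$ slow steps or more than $k/(200(2+K))$ blocked steps.

A blocked step has $(u_l^{-1}\cdot x_l^{-1}\zeta)_e\ge R-\Delta$, and $x_l$ depends only on $u_{l+1},\dots,u_k$. Prescribe the set of slow steps, or the set of blocked steps. Then sum the weights $e^{-vM}$ over $u_1,u_2,\dots$ in this order, using Lemma \ref{count}. The number of costly sequences, times $e^{-vkM}$, is at most
\[
(2C_1)^k\left[(C_1/\kappa)^{k/20400}+(C_1/(R-\Delta))^{k/(200(2+K))}\right].
\]
Choose $\kappa$, and then $R$, so that each of the two terms is at most $4^{-k}$. Choose $M$ last.
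\end{proof}

These parameters are now fixed.

\begin{definition}
A word geodesic $\alpha$ is \emph{$m$-good toward $\zeta$} if every sequence $\alpha_i,\alpha_{i+M},\dots,\alpha_{i+kM}$ has cost toward $\zeta$ at most $kM/8+m$. The \emph{normal path} of $g$ is the lexicographically least word geodesic from $e$ to $g$. The element $g$ is \emph{$m$-good} if its normal path is $m$-good toward $g$ and the reversed path is $m$-good toward $e$.
\end{definition}

By \eqref{progress}, a geodesic that is $m$-good toward $\zeta$ satisfies, for $i\le j$,
\begin{equation}\label{good}
\begin{aligned}
\Lambda_\zeta(\alpha_i,\alpha_j)&\le(j-i)/8+O(m),\\
j-i&\le3\kappa(\beta(\alpha_i)-\beta(\alpha_j))+O(m).
\end{aligned}
\end{equation}
Hence it is $O(m)$-straight. A sequence violating the definition has $k\ge cm$ steps. Summing Proposition \ref{ld} over $i$, $k$ and the two remaining pieces of the path gives
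\begin{equation}\label{rare}
Z\{g:|g|=n,\ g\text{ is not $m$-good}\}=O(ne^{-cm}).
\end{equation}

\begin{lemma}\label{redirect}
Let $\alpha$ be a word geodesic from $y$ to $y'$ that is $m$-good toward $y'$. If $\alpha_i$ is near the center of $y,y',\xi$, then $\alpha_0,\dots,\alpha_i$ is $O(m)$-good toward $\xi$.
\end{lemma}

\begin{proof}
Let $l\le i-Cm$ with $C$ large. By straightness, after time $i$ the path $\alpha$ stays at $\rho$-distance at least $R$ from $\alpha_l$. So does $[\alpha_i,\xi]$. Otherwise $\alpha_i$ would be near $[y,\alpha_l]$, and $\alpha$ would pass near $\alpha_i$ by time $l$, contradicting straightness. Thus $U_R(\alpha_l,y')=U_R(\alpha_l,\xi)$. A step ending at $\alpha_l$ is therefore a link toward $y'$ exactly when it is a link toward $\xi$. The remaining steps cost $O(m)$.
\end{proof}

\section{Patterson--Sullivan measures}\label{ps}

The group acts on horofunctions by $(g^{-1}b)(y)=b(gy)-b(g)$. Let $\gamma^x(b)$ be the ray from $x$ defined by the same rule as $\gamma(b)=\gamma^e(b)$. The initial segments of $\gamma(b)$ are normal paths. If $\gamma_n(b)=g$ then $b(g)=-n$. So by \eqref{conf}, for every Borel set $\mathcal B$,
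\begin{equation}\label{dom}
\nu\{b:\gamma_n(b)=g,\ g^{-1}b\in\mathcal B\}\le e^{-vn}\nu(\mathcal B).
\end{equation}
The same holds for $\nu_s$, where the ray of a group element is a finite geodesic ending at that element.

\begin{lemma}\label{endpoint}
For $\nu$-almost every $b$, all the rays $\gamma^x(b)$ converge to one point $\xi(b)\in\partial X$, and $\liminf_n\rho(x,\gamma^x_n)/n\ge1/(3\kappa)$. In particular, the map $\xi$ is equivariant.
\end{lemma}

\begin{proof}
Let $n=kM$ and let $g$ have law $\nu_s$. Apply \eqref{dom}, Proposition \ref{ld} and \eqref{progress}. Outside a set of measure $2^{-k}$, either $|g|<n$ or
\[
n\le3\kappa(\|g\|-\rho(\gamma_n,g))\le3\kappa(\gamma_n\cdot g)_e .
\]
Since $\nu_s\le e^{s|x|}x\nu_s$, the corresponding statement for $\gamma^x$ fails with probability $O_x(2^{-k})$. So $(\gamma_n\cdot\gamma^x_n)_e\ge n/(3\kappa)-|x|-O(1)$ outside a set of measure $O_x(2^{-k})+\nu_s(B(e,n+|x|))$. This condition involves only finitely many values of the horofunction, so the estimate passes to $\nu$. The lemma follows from Borel--Cantelli and \eqref{comp}.
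\end{proof}

Divide $\gamma(b)$ into blocks of length $M$, and give each block its cost toward $\xi(b)$. By \eqref{dom}, equivariance and Proposition \ref{ld}, any prescribed run of $k$ blocks satisfies
\begin{equation}\label{rayld}
\nu\{\text{its cost exceeds }kM/100\}\le C_12^{-k}.
\end{equation}
Call a time $n=lM$ a \emph{hub} if every run of blocks that starts or ends at time $n$ has cost at most one eighth of its length.

\begin{lemma}\label{hubs}
Given $k$ consecutive multiples of $M$, more than half of them are hubs, outside a set of $\nu$-measure $O(e^{-ck})$.
\end{lemma}

\begin{proof}
By \eqref{rayld}, we may assume that every run of at least $k$ blocks containing one of these times costs at most $1/100$ of its length. The shorter runs that start or end at these times all lie in a single run of between $k$ and $3k$ blocks. Its cost is at most $3kM/100$. By the one-sided maximal inequality, at most $24k/100$ of the times start a run that is too costly. The same bound holds for the times that end one.
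\end{proof}

Let $\Omega$ be an invariant set of full measure on which Lemma \ref{endpoint} holds and there are infinitely many hubs. From now on all horofunctions lie in $\Omega$. At a hub $n$, the inequalities \eqref{good} hold for $\gamma$ with $\zeta=\xi(b)$, error $O(1)$, and all $i\le n\le j$. By \eqref{access}, $e$ and $\xi(b)$ are $O(1)$-accessible from $\gamma_n$. Also $(e\cdot\xi(b))_{\gamma_n}=O(1)$, since otherwise the two halves of $\gamma$ would come near each other at distant times.

\begin{definition}
Fix a large integer $A_1$. A \emph{cell} $E$ is a nonempty set consisting of all $\xi\in\partial X$ that are $A_1$-accessible from $e$ and lie in a given component $U$ of $\{\|x\|\ge A_1\}$. A point $x\in\G$ is \emph{behind} $pE$ if it is $A_1$-accessible from $p$ and $x\notin pU$. The \emph{type} of $b$ at $p$ is the restriction of $p^{-1}b$ to $B(e,D)$, where $D$ is the constant of the next lemma.
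\end{definition}

If $x$ is behind $pE$, then $p$ is near $[x,\xi]$ for all $\xi\in pE$. There are finitely many cells, because each of these components $U$ contains an element of bounded length. There are also finitely many types.

We take $A_1$ so large that at every hub $n$ the point $\xi(b)$ lies in a translate $\gamma_nE$ with $e$ behind it. We call this translate the \emph{cell of the hub}. Almost every $\xi$ is $A$-accessible from $e$ for some $A$, by \eqref{rayld}. The quasi-invariant measure $\bn$ is not a Dirac mass, since $\G$ fixes no point of $\partial X$. So we may also assume that at least two cells have positive measure.

\begin{lemma}\label{cells}
There is a constant $D$ with the following properties.
\begin{enumerate}
\item If $x$ is behind $pE$ and $\xi(b)\in pE$, then
\[
b(x)=\min_{z\in B(p,D)}\big(d(x,z)+b(z)\big).
\]
In particular, $b(x)-b(p)$ is determined by the type of $b$ at $p$.
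\item If $e$ is behind $pE$, then $\bn\asymp e^{-v|p|}p\bn$ on $pE$. Each point $\xi(b)$ lies in $O(1)$ such sets with a given value of $|p|$.
\item If a hub is large enough in terms of $|x|$, then $x$ is behind its cell.
\item If $\xi(b)=\xi(b')$ then $\sup|b-b'|=O(1)$. Otherwise $b-b'$ is unbounded.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cut Lemma, $\gamma^x(b)$ meets a ball $B(p,D)$ of fixed radius. This proves (1). With $x=e$ it gives $b(p)=-|p|+O(1)$ and $d(p,\gamma_{|p|})\le2D$, which proves (2).

For (3), let $p=\gamma_n$. For $t\le\|p\|-|x|-\Delta$ we have $U_t(p,x)=U_t(p,e)$. For larger $t$ we have $d(p,x)\le3\kappa\|p\|+|x|+O(1)\le10\kappa t$, once $n$ is large.

For (4), suppose $\xi(b)=\xi(b')$ and let $p$ be a far hub point of $b$. By (1) and (3), both $b(x)$ and $b'(x)$ equal $d(x,p)-|p|+O(1)$. Now suppose the endpoints differ. The Cut Lemma for $b'$, with $p=e$, $x=\gamma_n(b)$ and $A'=n$, gives $b'(x)\ge n/2-O_{b,b'}(1)$. On the other hand $b(x)=-n$.
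\end{proof}

By (4), $\bn$ is quasiconformal: $\frac{d(g\bn)}{d\bn}(\xi(b))\asymp e^{-vb(g)}$.

\section{Spikes}\label{spikes}

\subsection{The weight}
Fix $b$ and write $\xi=\xi(b)$. For $y,w\in\G$ define
\begin{align*}
V_w(y)&=\inf_{q\in\G}\big\{\Lambda_\xi(y,q)+b(q)+K\rho(q,w)\big\},\\
\Psi(y)&=\sup\big\{\tfrac14\rho(y,w)+V_w(y):\ w\text{ screens $y$ from }\xi\big\},\\
P(y)&=\Psi(y)-b(y).
\end{align*}
We write $\Psi(y,b)$ and $P(y,b)$ when $b$ varies. The function $V_w$ is $K$-Lipschitz in $w$ for $\rho$. Every vertex of $[y,\xi]$ screens $y$ from $\xi$, and every screening point is near this ray. So, up to an error $O(1)$, the supremum may be taken over $[y,\xi]$.

The idea is that $b$ drops at no cost along a run of links, so that $P(y)$ is small if the ray from $y$ is typical. A long stretch without links pushes the supremum far ahead. In that case $\Psi(y)$ depends on $y$ mainly through the term $\frac14\rho(y,w)$, which is controlled by the hyperbolicity of $X$.

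Let $r=\rho(y,w)$. Suppose that a chain from $y$ to $q$ has
\[
\text{cost}+b(q)+K\rho(q,w)\le b(y)+W ,
\]
and put $J=J_\rho+\rho(q,w)$. By \eqref{chain}, its length is at most $2\kappa r+2\kappa J+J_d$. The function $b$ drops by at most this length. Therefore
\begin{equation}\label{coercive}
J_d+98\kappa J\le W+2\kappa r,\qquad\text{length}\le W+4\kappa r .
\end{equation}

\begin{lemma}\label{basic}
We have $0\le P<\infty$ and $|\Psi(x)-\Psi(y)|=O(d(x,y))$. At a hub, $P(\gamma_n)=O(1)$. Moreover,
\begin{equation}\label{penacc}
d(y,U_t(y,\xi))\le5\kappa t+O(P(y)+1)\quad\text{for all }t .
\end{equation}
\end{lemma}

\begin{proof}
For $w=y$, \eqref{coercive} forces $W\ge0$, so $P\ge0$. Neighboring points are joined by a jump of bounded cost, and their rays to $\xi$ are near each other. This gives the Lipschitz bound. At a hub, each $w\in[\gamma_n,\xi]$ is near some $\gamma_{n+t}$. Its term in the supremum is then at most $t/4+t/8+b(\gamma_n)-t+O(1)$. This bounds $P(\gamma_n)$, and it follows that $P$ is finite everywhere.

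For \eqref{penacc}, take $w\in[y,\xi]$ with $r=\frac{11}{10}t+C(P(y)+1)+O(1)$ and $C$ large. Choose a chain as above with $W=P(y)+1$. By \eqref{coercive}, $\rho(q,w)\le r/49+W$. Hence $(q\cdot\xi)_y\ge t+\Delta$, so $q\in U_t(y,\xi)$. Also $d(y,q)\le W+4\kappa r$.
\end{proof}

The measure that we shall make stationary is
\[
\bp=\xi_*\phi,\qquad\text{where }\phi=e^{-vP(e,\cdot)}\nu .
\]
It is equivalent to $\bn$, and $\bp\le\bn$. Since $P(g,b)=P(e,g^{-1}b)$, we have
\begin{equation}\label{translate}
g\phi=e^{-v\Psi(g,\cdot)}\nu,\qquad g\bp\le e^{O(|g|)}\bp .
\end{equation}
Define $\overline P\ge0$ on $\partial X$ by $\bp=e^{-v\overline P}\bn$. By Lemma \ref{cells}(4), $P(e,\cdot)$ varies by $O(1)$ on each fiber of $\xi$. So, after removing an invariant null set from $\Omega$,
\begin{equation}\label{fiber}
P(y,b)=\overline P(y^{-1}\xi(b))+O(1).
\end{equation}

\subsection{Moving the base point}
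The next lemma says that a chain gains nothing by bypassing a straight path.

\begin{lemma}\label{key}
If there is an $m$-straight path $\alpha$ from $g$ to $z$, then for all $x\in\G$,
\[
2d(x,z)\le\Lambda_\xi(g,x)+K\rho(x,z)+O(m).
\]
\end{lemma}

\begin{proof}
Take a chain from $g$ to $x$. We may merge consecutive jumps. Put $\Xi=\Xi(M)$, and note that $M\ge12\kappa L$. Let $x'$ be the last vertex of the chain within word distance $\Xi$ of $\alpha$, say within $\Xi$ of $\alpha_i$. Put $T=\rho(\alpha_i,z)$. For the part of the chain after $x'$, let $n$ be the number of links and let $J_d,J_\rho$ be the totals for the jumps. Put $J=J_\rho+\rho(x,z)$.

Form a path in $X$ from $\alpha_i$ to $z$ as follows. Go to $x'$, then follow the chain, and finish with $[x,z]$. Links are filled in by word geodesics and jumps by geodesics of $X$. Put marks on $[\alpha_i,z]$. By \eqref{markov}, at least $3T/(4L)-O(m)$ windows are crossed by $\alpha$ in time at most $12\kappa L$.

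Our path cannot cross any of these windows within a single link. If it did, Lemma \ref{window} would place the end of that link within $\Xi$ of $\alpha$, contrary to the choice of $x'$. At most $2J/L+O(1)$ windows are crossed within a single one of the other pieces. At most $2n+O(1)$ are crossed in more than one piece. By \eqref{chain}, $nM/\kappa\le2(T+J)+O(1)$. Hence
\[
\tfrac34T\le2J+\frac{4\kappa L}{M}(T+J)+O(m),\qquad\text{so}\qquad T\le5J+O(m).
\]
Straightness gives $d(x',z)\le3\kappa T+O(m)$. From \eqref{chain} we get $d(x',x)\le2\kappa(T+J)+J_d+O(1)$. Thus $2d(x,z)\le2J_d+54\kappa J+O(m)$, which proves the lemma because $K\ge54\kappa$.
\end{proof}

\begin{lemma}\label{move}
\leavevmode
\begin{enumerate}
\item If $z$ is near $[g,\xi]$ and there is an $m$-straight path from $g$ to $z$, then
\[
\Psi(g)\ge\Psi(z)+\tfrac14\rho(g,z)-O(m).
\]
\item Let $\alpha$ be a word path of length $n$ from $y$ to $z$, with $\Lambda_\xi(y,\alpha_t)\le t/8+m$ for all $t$. Then every $w$ that screens $y$ from $\xi$ satisfies
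\[
\tfrac14\rho(y,w)+V_w(y)\le\max\big\{b(z)+n-\tfrac12\rho(y,w),\ \Psi(z)+\tfrac n2\big\}+O(m).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $w\in[z,\xi]$. It is near $[g,\xi]$, and $\rho(g,w)=\rho(g,z)+\rho(z,w)+O(1)$. So it suffices to prove $V_w(z)\le V_w(g)+O(m)$.

Take a chain from $g$ to $q$, followed by the segment $[q,w]$. By the bottleneck property, some step or this last segment passes near $z$. Suppose first that a step $(x,x')$ does. We may treat it as a jump, at extra cost $O(1)$. Then $\rho(x,z)+\rho(z,x')\le\rho(x,x')+O(1)$, and Lemma \ref{key} gives
\[
2d(z,x')+K\rho(z,x')\le\Lambda_\xi(g,x)+2d(x,x')+K\rho(x,x')+O(m).
\]
So we may replace the part of the chain up to $x'$ by a single jump from $z$. Suppose instead that $[q,w]$ passes near $z$. Then the trivial chain at $z$ and Lemma \ref{key} give
\[
V_w(z)\le b(q)+d(q,z)+K\rho(z,w)\le b(q)+\Lambda_\xi(g,q)+K\rho(q,w)+O(m).
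\]

(2) The point $w$ is near $[z,\xi]$ or near $[y,z]$. In the first case its term is at most $\frac14\rho(y,z)+\Lambda_\xi(y,z)+\Psi(z)+O(1)$. In the second case $w$ is near some $\alpha_t$, and $t\ge\rho(y,w)-O(1)$. Since $b(\alpha_t)\le b(z)+n-t$, its term is at most $t/4+t/8+b(z)+n-t+O(m)$.
\end{proof}

\subsection{Radon--Nikodym derivatives are spikes}
Put $f_g=d(g\phi)/d\phi$. For given $b$, let $z_g$ be a vertex on the normal path of $g$ that is near the center of $e,g,\xi(b)$.

\begin{proposition}\label{spike}
For all $b$, all $m\ge1$ and all $0\le k\le n$,
\[
\sum_g e^{-vn}f_g(b)\le e^{O(m)-ck},
\]
where the sum is over the $m$-good $g$ with $|g|=n$ for which $d(z_g,g)\ge k$ or $P(z_g)\ge k$. In particular, the sum over all $m$-good $g$ of length $n$ is at most $e^{O(m)}$.
\end{proposition}

\begin{proof}
Write $z=z_g$, $i=|z|$ and $j=n-i$. By Lemma \ref{redirect}, the normal path is $O(m)$-good toward $\xi$ up to $z$. So Lemma \ref{move} gives
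\begin{align*}
\Psi(e)&\le\Psi(z)+i-\min\{P(z),i/2\}+O(m),\\
\Psi(g)&\ge\Psi(z)+j/(12\kappa)-O(m).
\end{align*}
By \eqref{translate},
\[
e^{-vn}f_g(b)\le\exp\Big(-vj-\frac{vj}{12\kappa}-v\min\{P(z),i/2\}+O(m)\Big).
\]
For a given $z$ there are at most $C_1e^{vj}$ elements $g$.

For a given $i$ there are at most $e^{O(m)}$ points $z$. Indeed, let $z,z'$ be two of them, with $\|z\|\le\|z'\|$. Both are near $[e,\xi]$, so the normal path of $z'$ has a vertex $z''$ near $z$. By Lemma \ref{sync}, $d(z,z'')=O(m)$. Since $|z|=|z'|$, it follows that $d(z,z')=O(m)$.

Finally, every term of the sum has $j+\min\{P(z),i/2\}\ge k/2$. Summing over $j$ gives the result.
\end{proof}

\section{Basis}\label{basis}

Let $\cV\subset L^\infty(\bn)$ be the space of densities $d\xi_*(\eta\nu)/d\bn$, where $\eta$ is a function of the type at $e$. It is finite-dimensional. So on each cell $E$ its $L^1$ and $L^\infty$ norms are equivalent. Put $E^{(k)}=\{\xi\in E:\overline P(\xi)\le k\}$. Statements about subsets of $\partial X$ hold up to null sets.

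\subsection{Old spikes lie in $\cV$}

\begin{lemma}\label{resolve}
For each $C_*\ge1$ there is $C_{**}$ with the following property. Let $p$ and $p_0$ be $m$-good, with $|p|\ge|p_0|+C_{**}m$, and let $d(x,p_0)\le C_*m$. Suppose $e$ is behind $pE$. Then on $pE^{(C_*m)}$ we have $x\bp=p(f\bn)$ for some $f\in\cV$.
\end{lemma}

\begin{proof}
In this proof implicit constants may depend on $C_*$, but not on $C_{**}$. Let $\xi=\xi(b)\in pE^{(C_*m)}$. We have $x\phi=e^{-v(\Psi(x)-b(p))}p\nu$. So it suffices to show that $\Psi(x)-b(p)$ depends only on the type of $b$ at $p$.

\emph{A good path from $x$ to $p$.} Choose vertices $z,z_0$ on the normal paths of $p,p_0$ near the center of $e,p,p_0$. By Lemma \ref{sync}, $d(z,z_0)=O(m)$. Hence $d(z,p)\ge C_{**}m-O(m)$. By straightness, $T=\rho(z,p)$ exceeds any prescribed multiple of $m$ when $C_{**}$ is large. Since $p$ is near $[e,\xi]$, the point $z_0$ is also near the center of $e,p_0,\xi$.

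Let $\alpha$ be the following path. It goes from $x$ to $p_0$ by a word geodesic, back along the normal path to $z_0$, across to $z$ by a word geodesic, and along the normal path to $p$. Let $n$ be its length. By Lemma \ref{redirect}, its two long pieces are $O(m)$-good toward $\xi$. The other two pieces have length $O(m)$. So $\alpha$ satisfies \eqref{good} with $\zeta=\xi$.

By \eqref{access} and \eqref{concat}, the points $x$ and $\xi$ are $O(m)$-accessible from $z$, and $(x\cdot\xi)_z=O(m)$. The same statements hold for $z$ and $\xi$ as seen from $p$. Applying the Cut Lemma at $z$ and at $p$ gives
\[
b(x)\ge b(p)+d(x,z)+d(z,p)-O(m)\ge b(p)+n-O(m).
\]

\emph{The value $\Psi(x)$ is local.} By Lemma \ref{move}(2), the term of $w$ in $\Psi(x)$ is at most
\[
b(x)+\max\{-\tfrac12\rho(x,w),\ P(p)-\tfrac n2\}+O(m).
\]
Here $P(p)=O(m)$ by \eqref{fiber}, and $n\ge T$. Since $\Psi(x)\ge b(x)$, only points $w$ with $\rho(x,w)=O(m)$ matter when $C_{**}$ is large. For these points, compare with the trivial chain and apply \eqref{coercive}. This shows that only chains of length $O(m)$ matter.

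Thus there is $C'$, independent of $C_{**}$, such that $\Psi(x)$ is determined by two things: the values of $b$ on $B(x,C'm)$, and the screening relations with screening point at $\rho$-distance at most $C'm$ from $x$.

\emph{Both are determined by the type.} Let $y\in B(x,C'm)$. For $t\le T-O(m)$ we have $U_t(p,y)=U_t(p,e)$. For larger $t$, run $\alpha$ backward and continue to $y$. By \eqref{access}, $d(p,U_t(p,y))\le3\kappa t+O(m)\le10\kappa t$. Likewise $d(p,y)\le10\kappa\rho(p,y)$. So $y$ is behind $pE$, and Lemma \ref{cells}(1) determines $b(y)-b(p)$.

In particular $x$ is behind $pE$. So all of $pE$ lies in a single component $U_t(x,p)$ with $t=\rho(x,p)-O(1)>C'm+R$. The screening relations in question are therefore the same for all $\xi\in pE$.
\end{proof}

\subsection{Fitting new spikes under a function in $\cV$}

\begin{lemma}\label{flat}
Let $E$ be a cell, and let $f\in\cV$ be positive on a subset of $E$ of positive measure. Then there is a translate $qE'\subset E$ of a cell of positive measure on which $f$ has a positive essential infimum.
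\end{lemma}

\begin{proof}
Choose $a>0$ such that $F=\{\xi\in E:f(\xi)\ge2a\}$ has positive measure, and let $\epsilon>0$. The partitions of $\partial X$ by the components $U_t(e,\cdot)$ increase and generate the Borel sets. So there is a function $f'$, constant on the atoms of one of them, with $\int|f-f'|\,d\bn\le\epsilon$.

By Lemma \ref{hubs}, there are arbitrarily large $n$ with
\[
\nu\{b:\xi(b)\in F,\ n\text{ is a hub}\}\ge\bn(F)/3 .
\]
Consider the cells $Q=qE'$, with $q=\gamma_n(b)$, of the hubs in this set. If $n$ is large, then $f'$ is constant on each $Q$. By Lemma \ref{cells}(3), all of $B(e,D)$ is behind $Q$.

We also have $Q\subset E$. Let $\xi'\in Q$. For $t\le\|q\|-O(1)$, \eqref{concat} gives $U_t(e,\xi')=U_t(e,\xi(b))$. For larger $t$ it gives
\[
d(e,U_t(e,\xi'))\le n+10\kappa(t-\|q\|)+O(1)\le10\kappa t,
\]
because $n\le3\kappa\|q\|+O(1)$.

By Lemma \ref{cells}(2), the sets $Q$ have bounded overlap. They cover at least a third of $F$. So one of them meets $F$ in positive measure and satisfies
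\[
\int_Q|f-f'|\,d\bn=O\big(\epsilon\,\bn(Q)/\bn(F)\big).
\]
By Lemma \ref{cells}(1), on $Q$ we have $(f-f')\bn=q(f''\bn)$ with $f''\in\cV$. Now use the equivalence of norms on $E'$ together with Lemma \ref{cells}(2). This gives $|f-f'|=O(\epsilon/\bn(F))$ almost everywhere on $Q$. Since $f'$ is constant on $Q$ and $Q$ meets $F$, we get $f\ge a$ on $Q$ when $\epsilon$ is small.
\end{proof}

\begin{lemma}\label{concentrate}
Let $E$ be a cell of positive measure. For all large $k$ there is a measure $\psi$ on $B(e,k)$, of mass at least $k^{-C}$, such that
\[
\psi*\bp\le(1_{E^{(k)}}+e^{-ck})\bp .
\]
\end{lemma}

\begin{proof}
Let $n=\lfloor\epsilon k\rfloor$, with $\epsilon>0$ small, and let $m=C\log n$, with $C$ large. Let $F$ be the set of $m$-good $y$ with $|y|=n$ for which some $\xi_y\in E$ has $(y\cdot\xi_y)_e\ge n/(4\kappa)$. By \eqref{rayld} and \eqref{progress}, $(\gamma_n\cdot\xi(b))_e\ge n/(4\kappa)$ with probability tending to one. Together with \eqref{dom} and \eqref{rare}, this gives $Z(F)\ge\bn(E)/2$ for large $n$.

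Suppose that $b$ and $y\in F$ satisfy $d(z_y,y)<\epsilon n$ and $P(z_y)<\epsilon n$. We claim that $\xi=\xi(b)$ lies in $E^{(k)}$. By straightness, $(y\cdot\xi)_e=\|z_y\|+O(1)\ge n/(4\kappa)$. So $U_t(e,\xi)=U_t(e,\xi_y)$ for $t\le n/(5\kappa)$. For larger $t$, follow the normal path up to $z_y$ and use \eqref{concat}, \eqref{access} and \eqref{penacc}. This gives
\[
d(e,U_t(e,\xi))\le5\kappa t+O(\epsilon n+m)\le10\kappa t .
\]
Hence $\xi\in E$. By Lemma \ref{basic} and \eqref{fiber}, $\overline P(\xi)=O(n)$, which is at most $k$. This proves the claim.

By Proposition \ref{spike}, $\sum_{y\in F}e^{-vn}f_y$ is at most $e^{O(m)}$ everywhere. By the claim, it is at most $e^{O(m)-c\epsilon n}$ outside $\xi^{-1}(E^{(k)})$. Since $e^{O(m)}=n^{O(1)}$, we can take $\psi=n^{-C'}\sum_{y\in F}e^{-vn}\delta_y$ with $C'$ large.
\end{proof}

\begin{proposition}\label{fit}
For all large $k$ the following holds. Let $E$ be a cell, let $f\in\cV$ be nonnegative on $E^{(k)}$, and put $a=\int_{E^{(k)}}f\,d\bn$. Then there is a measure $\psi$ on $B(e,k)$, of mass at least $k^{-C}a$, with
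\[
\psi*\bp\le1_{E^{(k)}}f\bn+ae^{-ck}\bp .
\]
\end{proposition}

\begin{proof}
We may assume $a>0$ and normalize so that $\int_E|f|\,d\bn=1$. Then $a\le1$. We have $\bn(E\setminus E^{(k)})\to0$, so equivalence of norms gives $\int_Ef\,d\bn\ge1/2$ for large $k$. The functions in $\cV|_E$ satisfying these two conditions form a compact set. The conclusion of Lemma \ref{flat} is an open condition on $f$. Hence $f\ge c$ on some $qE'\subset E$, where $(q,E')$ belongs to a fixed finite list and $c>0$ is fixed.

Apply Lemma \ref{concentrate} to $E'$ with $k/2$ in place of $k$, and translate the resulting measure by $q$. For large $k$ we have $qE'^{(k/2)}\subset E^{(k)}$, by Lemma \ref{basic} and \eqref{fiber}. Also $q\bp\le C\bp\le C\bn$. Multiplying by a small fixed multiple of $a$ gives $\psi$.
\end{proof}

\subsection{The inductive step}
Let $\cM(N,m)$ be the set of points within distance $C_*m$ of an $m$-good element of length at most $N$. The constant $C_*$ is chosen in the next proof. We write $|\lambda|$ for the total mass of a measure $\lambda$.

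\begin{theorem}\label{step}
There are constants $C_2\ge1$ and $c>0$ such that the following holds for all $N$, all large $m$ and all $0\le\theta\le1$. Let $\mu_0$ be a measure on $\cM(N,m)$ with $\sigma:=\theta\bp-\mu_0*\bp\ge0$. Then there is a measure $\lambda$ on $\cM(N+C_2m,m)$ such that
\[
\lambda*\bp\le\sigma+e^{-m}\bp,\qquad|\lambda|\ge m^{-C_2}\big(\theta-|\mu_0|-C_2(N+m)e^{-cm}\big).
\]
\end{theorem}

\begin{proof}
Put $k=C_*m$. Consider the pairs $(p,E)$ such that $p$ is $m$-good, $e$ is behind $pE$, and
\[
N+C_{**}m\le|p|\le N+(C_{**}+1)m .
\]
By Lemma \ref{hubs}, \eqref{rare} and Lemma \ref{basic}, the sets $pE^{(k)}$ cover $\partial X$ up to $\bn$-measure $O((N+m)e^{-cm})$. By Lemma \ref{cells}(2), the sets $pE$ overlap at most $O(m)$ times. Put $a_{p,E}=\sigma(pE^{(k)})$. Since $\sigma\le\bn$, we have $a_{p,E}=O(e^{-v|p|})$ and
\[
\sum a_{p,E}\ge(\theta-|\mu_0|)\,|\bp|-O((N+m)e^{-cm}).
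\]

Apply Lemma \ref{resolve} to $x=e$ and to each $x$ in the support of $\mu_0$. It shows that on $pE^{(k)}$ we have $\sigma=p(f\bn)$ with $f\in\cV$. This function is nonnegative on $E^{(k)}$ and has integral $a_{p,E}$ there. Let $\psi_{p,E}$ be the measure given by Proposition \ref{fit}, and put $\lambda'=\sum\delta_p*\psi_{p,E}$. By Proposition \ref{spike},
\begin{align*}
\lambda'*\bp&\le\sum1_{pE}\,\sigma+O(e^{-ck})\sum_pe^{-v|p|}\,p\bp\\
&\le Cm\big(\sigma+e^{Cm-ck}\bp\big).
\end{align*}
In this display $C$ and $c$ do not depend on $C_*$. Choose $C_*$ so that $cC_*\ge C+1$, and put $\lambda=\lambda'/(Cm)$. Its mass is at least $m^{-O(1)}\sum a_{p,E}$, and its support is as required.
\end{proof}

\section{Existence of the moment and proofs of the main theorems}\label{moment}

We use three results of Maher and Tiozzo \cite[Theorems 1.1, 1.2 and 1.5]{MT}. They concern a non-elementary random walk on a countable group acting on a separable geodesic hyperbolic space.
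\begin{itemize}
\item The walk converges almost surely to the boundary, and its hitting measure is the only stationary probability measure there.
\item If the walk has finite first moment, it has positive linear drift in that space.
\item If the action is acylindrical and the walk has finite entropy and finite logarithmic moment, then the boundary with the hitting measure is the Poisson boundary.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main1}]
Convergence of the rays is Lemma \ref{endpoint}. Put
\[
a=\frac1{2C_2},\qquad m_n=\lceil n^a\rceil,\qquad\theta_n=1-\sum_{j\ge n}e^{-m_j}.
\]
Start at an index $n_0$ so large that Theorem \ref{step} applies with $m=m_{n_0}$ and $\theta_{n_0}\ge1/2$. By \eqref{translate}, a small multiple $\mu_{n_0}$ of the counting measure on $S$ satisfies $\mu_{n_0}*\bp\le\theta_{n_0}\bp$. Put $N_{n_0}=0$ and $N_{n+1}=N_n+C_2m_n$.

Suppose that $\mu_n$ is supported on $\cM(N_n,m_n)$ and satisfies $\mu_n*\bp\le\theta_n\bp$. Add to it the measure $\lambda$ given by Theorem \ref{step}. Since $\theta_{n+1}=\theta_n+e^{-m_n}$, the sum $\mu_{n+1}$ has the same two properties at stage $n+1$.

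We have $N_n=O(n^2)$ and $m_n^{-C_2}\ge cn^{-1/2}$. So the numbers $s_n=\theta_n-|\mu_n|\in[0,1]$ satisfy
\[
s_{n+1}\le(1-cn^{-1/2})s_n+O(e^{-cn^a}).
\]
Iterate this from $n/2$ to $n$. Since $a\le1/2$, we obtain $1-|\mu_n|=O(e^{-cn^a})$, with a smaller $c$.

The increasing limit $\mu_\infty$ is therefore a probability measure. It satisfies $\mu_\infty*\bp\le\bp$, and equality holds because the two sides have the same mass. The measure $\mu_n$ is supported in a ball of radius $O(n^2)$. Hence $\sum_g\mu_\infty(g)\exp(|g|^{a/3})<\infty$.

Finally, put $\mu=\sum_{j\ge1}2^{-j}\mu_\infty^{*j}$. It has full support, and $\mu*\bp=\bp$. The function $|g|^{a/3}$ is subadditive, and $\sum_g\mu_\infty(g)\exp(\epsilon|g|^{a/3})<2$ for small $\epsilon>0$. So $\mu$ has the stated moment with $\tau=a/4$. By uniqueness of the stationary measure, the hitting measure is $\bp/|\bp|$. It is equivalent to $\bn$ and has bounded density.
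\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) Given $g$, choose a cell $E$ of positive measure whose component does not contain $g^{-1}$. This is possible because there are two such cells. Let $\epsilon>0$ and $\xi(b)\in E$. The Cut Lemma with $p=e$, $x=g^{-1}$ and $A'=|g|$ gives $b(g^{-1})\ge(1-\epsilon)|g|-O_\epsilon(1)$. By stationarity and \eqref{conf},
\[
\mu^{*n}(g)\,\bp(E)\le\bp(gE)\le\bn(gE)=\int_{\xi^{-1}(E)}e^{-vb(g^{-1})}\,d\nu\le C_\epsilon e^{-(1-\epsilon)v|g|}.
\]
There are finitely many cells, so $\bp(E)$ is bounded below. Therefore
\[
H(\mu^{*n})\ge(1-\epsilon)v\,\mathbb E|\omega_n|-O_\epsilon(1).
\]
This gives $h\ge\ell v$. The reverse inequality is Guivarc'h's.

(2) A measure with finite first moment on a finitely generated group has finite entropy. So the third result of Maher and Tiozzo applies.

(3) Let $\xi=\lim\omega_n$. Let $A_n\ge1$ be the least integer such that $\xi$ is $A_n$-accessible from $\omega_n$ and $(e\cdot\xi)_{\omega_n}\le A_n$. The point $\omega_n^{-1}\xi$ is independent of $\omega_n$, and its law is at most $C\bn$. By \eqref{rayld}, its accessibility constant has an exponential tail. By Lemma \ref{count}(3), \eqref{dom} and Fatou's lemma, $\bn\{\xi':(\zeta\cdot\xi')_e\ge t\}=O(1/t)$ uniformly in $\zeta$. Thus $\mathbb P(A_n>t)=O(1/t)$.

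Fix $\epsilon>0$ and put $n_j=\lceil(1+\epsilon)^j\rceil$. By Borel--Cantelli, $A_{n_j}=o(n_j)$ almost surely. Apply the Cut Lemma with $p=\omega_{n_j}$, $x=e$ and $A'=|\omega_{n_j}|$. It gives $d(\omega_{n_j},\gamma(b))=o(n_j)$ for every $b\in\Omega$ with $\xi(b)=\xi$. The law of large numbers for $\sum|g_i|$ then gives $\limsup d(\omega_n,\gamma(b))/n=O(\epsilon)$. Let $\epsilon\to0$ and use $|\omega_n|/n\to\ell$.
\end{proof}

\section{Application to other hyperbolic actions}\label{appl}

\begin{proof}[Proof of Corollary \ref{cor}]
The orbit map $\G\to Y$ is Lipschitz. So the walk has finite first moment in $Y$, converges to a point of $\partial Y$, and has positive drift there. Choose a sample path. Then choose $b$ according to the conditional measure of $\phi$ on the fiber of $\xi$ over $\lim\omega_n\in\partial X$. The resulting horofunction has law $\phi/|\phi|$, which is equivalent to $\nu$.

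By Theorem \ref{main2}(3), the distance in $Y$ from $\omega_no$ to $\gamma_{\lfloor\ell n\rfloor}(b)o$ is $o(n)$. Hence the Gromov product of these two points tends to infinity. Consecutive points of the ray are a bounded distance apart, so $\gamma_t(b)o$ converges to the same point of $\partial Y$ as the walk. Thus the limit exists for $\nu$-almost every $b$, and its law under $\phi/|\phi|$ is the hitting measure. The last assertion follows from the third result of Maher and Tiozzo.
\end{proof}

\end{document}
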